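\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\cpkk}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Irreducible exotic elliptic surfaces]{Irreducible exotic elliptic surfaces with vanishing Seiberg--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n\geq 5$ we find an irreducible smooth 4--manifold homeomorphic to the elliptic surface $E(n)$ whose Seiberg--Witten invariants vanish for both orientations. The same method gives irreducible, simply connected, almost complex 4--manifolds with $c_1^2<0$, including homeomorphic ones which have equal Seiberg--Witten invariants and are not diffeomorphic.
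\end{abstract}

\maketitle

\section{Introduction}

A closed smooth 4--manifold is \emph{irreducible} if in each of its connected sum decompositions one summand is a homotopy sphere. Simply connected examples are plentiful when $b_2^+$ is odd, that is, when the manifold admits an almost complex structure. Besides minimal symplectic manifolds, there are the nonsymplectic examples of Szab\'o \cite{Sz}, those given by knot surgery \cite{FSknot} and rational blow--down \cite{FSrb, SS}, and the small manifolds given by torus surgeries (see \cite{Bay} for recent ones). The standard proofs of irreducibility use basic classes, and say nothing if there are none. This leads to the question whether an irreducible, simply connected 4--manifold with $b_2^+>1$ odd must have nontrivial Seiberg--Witten invariants for at least one orientation; see \cite[Chapter~10]{GS} and \cite{St} for this circle of problems. To our knowledge no counterexample has appeared. Our main result provides them in the homeomorphism types of elliptic surfaces.

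\begin{thm}\label{t:m1}
For every odd $n\geq 5$ there is an irreducible smooth 4--manifold which is homeomorphic to $E(n)$ and has vanishing Seiberg--Witten invariants with both orientations.
\end{thm}

Two related questions ask whether irreducible, simply connected, almost complex 4--manifolds satisfy $c_1^2=2\chi+3\sigma\geq 0$, and whether they are classified by their homeomorphism type and Seiberg--Witten invariants. Regarding the second, the examples of \cite{FSsame} are not simply connected, those of \cite{Ba} are connected sums, and the Horikawa surfaces, long the standard test case, were recently shown to be diffeomorphic \cite{AK}. A variant of our construction answers both questions in the negative.

\begin{thm}\label{t:m2}
For every odd $n\geq 5$ the topological manifolds $E(n)\#2\cpkk$ and $E(n)\#4\cpkk$, which have $c_1^2=-2$ and $c_1^2=-4$, admit irreducible smooth structures. For odd $n\geq 11$ the second one admits at least three pairwise nondiffeomorphic irreducible smooth structures, all with vanishing Seiberg--Witten invariants.
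\end{thm}

We obtain only finitely many structures on each manifold, and we do not address the classification question for nonzero Seiberg--Witten invariants.

The proofs have a topological and a gauge theoretic part. The first follows the method of Stipsicz and Szab\'o \cite{SS}. A word in the mapping class group of the torus gives an elliptic fibration with a long cycle of spheres. A linear plumbing found in it is cut out along its lens space boundary, and an unused sphere of the cycle keeps the complement simply connected. In \cite{SS} the boundary is then filled with a rational ball. We fill it with the complement of the dual plumbing in another elliptic surface, and we do this twice. (Sums along $\mathbb{RP}^3$ go back, as far as we know, to Fintushel and Stern; cf.\ \cite{Ba2}.)

This operation kills the Seiberg--Witten invariants. In the second part we show that a two--dimensional instanton moduli space of the resulting manifold consists of an odd number of tori, each with the nonbounding spin structure. The model for this argument is Bauer's connected sum theorem \cite{Ba}, where circles of gluing parameters for monopoles produce the Hopf map. Mod 2 instanton invariants supported on such circles were studied by Fintushel and Stern \cite{FStor} and, for lens spaces, by Sasahira \cite{Sa}, following Furuta. Those invariants evaluate a cohomology class of degree one, which does not exist for our bundles.

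\section{Instantons and spin bordism}

Let $Y$ be a closed, oriented, simply connected 4--manifold. We identify homology and cohomology by Poincar\'e duality. For $w\in H^2(Y;\Z_2)$ we write $w^2\in\Z_4$ for the square of an integral lift. An $SO(3)$ vector bundle $\g\to Y$ is determined by $w=w_2(\g)$ and $p_1=-4\kappa$, subject only to $p_1\equiv w^2 \pmod 4$. For a connection $A$ on $\g$ the operator
\[
D_A=d_A^*\oplus d_A^+\colon \Omega^1(\g)\to\Omega^0(\g)\oplus\Omega^+(\g)
\]
has index $\ind A=8\kappa-3(1+b_2^+)$. An \emph{instanton} is an anti--self--dual connection, and it is \emph{regular} if $d_A^+$ is onto. If $w\neq0$, an instanton is either irreducible, with trivial stabilizer, or reducible, with stabilizer $SO(2)$.

We use the generic metrics theorems of \cite{FU} and \cite[Section~4.3]{DK}, always with $w\neq 0$. For a generic metric the irreducible instantons are regular. There are no reducible ones if $b_2^+>0$, and they are regular if $b_2^+=0$. If $b_2^+>1$, a generic path of metrics avoids reducibles and has a regular parametrized moduli space.

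Suppose now that $b_2^+(Y)>1$ and $b_2^+(Y)\equiv1\pmod 4$. Let $\g$ have index 2, and assume that $w\neq 0, w_2(Y)$. Notice that
\[
p_1(\g)=-1-\tfrac32(1+b_2^+)
\]
is even. Let $\B^*$ be the space of gauge equivalence classes of connections on $\g$ with trivial stabilizer. By a theorem of Akbulut, Mrowka and Ruan \cite{AMR}, the space $\B^*$ is simply connected whenever $w\neq w_2(Y)$. The operators $D_A$ define a virtual real vector bundle $I$ over $\B^*$, the index bundle.

\begin{lem}\label{l:spin}
The bundle $I$ is orientable and, once oriented, has a unique spin structure.
\end{lem}
\begin{proof}
Since $\B^*$ is simply connected, it is enough to show that $w_2(I)$ vanishes on every map $S^2\to\B^*$. Such a map gives a bundle $\mathbb G\to Y\times S^2$. Choose an almost complex structure on $Y$ compatible with the metric. The symbol of $D_A$ is then that of $\bar\partial^*\oplus\bar\partial$ on $(0,1)$--forms with values in $\g\otimes\mathbb C$. Hence over $S^2$ the bundle $I$ is complex, and the index theorem for families gives
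\[
c_1(I)[S^2]=\pm\tfrac12\langle p_1(\mathbb G)\,c_1(Y),[Y\times S^2]\rangle .
\]
Lift $w_2(\mathbb G)$ to an integral class $c+kh$, where $c\in H^2(Y;\Z)$ and $h$ generates $H^2(S^2;\Z)$. As $p_1(\mathbb G)\equiv(c+kh)^2\pmod4$, we get
\[
c_1(I)[S^2]\equiv k\,c\cdot c_1(Y)\equiv k\,c^2\equiv k\,p_1(\g)\equiv0\pmod 2. \qedhere
\]
\end{proof}

Call a metric \emph{good} if all instantons on $\g$ are irreducible and regular, and there are no instantons of smaller index with the same $w_2$. Generic metrics are good. For a good metric the moduli space $M\subset\B^*$ is a closed surface, by Uhlenbeck compactness. Since $TM=I|_M$, it is a spin surface. Set
\[
\Theta_Y(w)=[M]\in\Omega_2^{\rm spin}=\Z_2 .
\]
A generic path between two good metrics gives a three--dimensional cobordism $W$ of the moduli spaces. It is compact, since the lower strata have negative dimension. It is a spin cobordism, since $TW$ is stably the pull--back of $I$. Thus $\Theta_Y(w)$ does not depend on the metric, and clearly it does not depend on the orientation of $I$. We put $\Theta_Y(w)=0$ if $w\in\{0,w_2(Y)\}$ or if there is no bundle of index 2 with $w_2=w$. The function
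\[
\Theta_Y\colon H^2(Y;\Z_2)\to\Z_2
\]
is then invariant under orientation preserving diffeomorphisms. Recall that the nonzero element of $\Omega_2^{\rm spin}$ is the torus with the spin structure of its translation invariant framing.

\begin{prop}\label{p:sum}
If $Y=Y_1\#Y_2$ and $w$ is nonzero on both summands, then $\Theta_Y(w)=0$.
\end{prop}
\begin{proof}
We may assume $b_2^+(Y_1)>0$. Take generic metrics on the summands and shrink the neck, as in \cite[Sections~7.2, 7.3 and 9.3]{DK}. Instantons of index at most 2 converge weakly to pairs $(A_1,A_2)$ with
\[
\ind A_1+\ind A_2+3\leq 2 .
\]
Here $A_1$ is irreducible, so $\ind A_1\geq0$. Hence $\ind A_2<0$, which forces $A_2$ to be reducible and $Y_2$ to be negative definite. If $\ell\neq0$ is the Euler class of the reduction, then $\ind A_2=-2\ell^2-3\geq-1$. So equality holds throughout, no energy is lost, and $A_1,A_2$ are regular and isolated. By the gluing theorem a metric with a small neck is good, and $M$ is a possibly empty union of copies of $SO(3)/SO(2)=S^2$. The only spin structure on $S^2$ bounds.
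\end{proof}

The nonvanishing results will rest on the following known computation.

\begin{lem}\label{l:don}
Let $r\geq1$, and let $0\neq w\in H^2(E(2r);\Z_2)$ satisfy $w^2\equiv 2r \pmod 4$. Then there is a bundle of index zero with $w_2=w$. Its instanton count is odd if and only if $r=1$ or $w\cdot F=1$, where $F$ is the fiber class.
\end{lem}
\begin{proof}
Index zero means $p_1=-6r$, so the bundle exists. The count is the constant term of the Donaldson series associated with a lift of $w$. The untwisted series of $E(2r)$ is $\exp(Q/2)\sinh^{2r-2}F$, and twisting multiplies the coefficient of $e^{K}$ by $(-1)^{(w^2+K\cdot w)/2}$; see \cite{KM, FSrb}. The result is $\pm\exp(Q/2)\cosh^{2r-2}F$ if $w\cdot F$ is odd, and $\pm\exp(Q/2)\sinh^{2r-2}F$ if it is even.
\end{proof}

\section{Lens spaces and gluing}

Let $L=\pm L(p,1)$ with $p\in\{2,4\}$, equipped with the round metric. Up to isomorphism $L$ carries exactly one flat $SO(3)$ connection with $w_2\neq0$. This connection $\rho$ has holonomy the rotation by $2\pi/p$. We have $H^1(L;\rho)=0$, and $H^0(L;\rho)$ is spanned by a parallel unit section $\xi$. The stabilizer $\Gamma$ of $\rho$ is $SO(2)$ for $p=4$ and $O(2)$ for $p=2$. Its identity component consists of the rotations about $\xi$.

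We recall the standard theory on manifolds with cylindrical ends; see \cite[Chapters~3 and~4]{D} and \cite{MMR}. Let $Z$ be compact and simply connected, with boundary a union of such lens spaces, and let $\hat Z$ be the result of attaching half cylinders. We consider finite energy instantons on $\hat Z$ with $w_2$ nonzero on every end. They converge exponentially to $\rho$. Fix a small $\delta>0$. On an end with coordinate $t$, we use either \emph{decaying} sections, with Sobolev weight $e^{\delta t}$, or \emph{growing} sections, with weight $e^{-\delta t}$. On decaying sections $D_A$ has index
\begin{equation}\label{e:ind}
\ind A=8\kappa(A)-3(1+b_2^+(Z))+\sum_{\rm ends}(1+\epsilon),
\end{equation}
where $\kappa(A)$ is the Chern--Weil integral and
\[
\epsilon=\pm\frac2p\sum_{k=1}^{p-1}\cot^2\frac{\pi k}p\,\sin^2\frac{\pi k}p ;
\]
see \cite{FSpf}. Thus $\epsilon=0$ for $p=2$ and $\epsilon=\pm\frac12$ for $p=4$, and the sign changes with the orientation of the lens space. Allowing growth on an end raises the index by one. A growing solution of $D_Aa=0$ is asymptotic to a constant multiple of $\xi\,dt$, and it decays if this multiple is zero.

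If $b_2^+(Z)>0$, we always choose a generic metric. Then all instantons with $w_2\neq0$ are irreducible and regular, so $D_A$ is onto and $\ind A\geq 0$. There are finitely many of index zero.

We also need two negative definite pieces. Let $N(p)$ be the disk bundle over $S^2$ with Euler number $-p$, and let $C(p)$ be the linear plumbing of $p-1$ spheres of square $-2$. Then $\partial C(p)=-\partial N(p)$, and $C(2)=N(2)$.

\begin{lem}\label{l:plumb}
Let $C$ be $C(p)$ or $N(p)$, and let $v\in H^2(C;\Z_2)$ be nonzero on $\partial C$. For a suitable metric on $\hat C$ there is exactly one instanton of negative index with $w_2=v$. It is reducible and regular, and its index is $-1$.
\end{lem}
\begin{proof}
The reducible instantons correspond to the pairs $\pm\ell$ of integral lifts of $v$, and have index $-2\ell^2-2+\epsilon$. In each case exactly one pair minimizes $-\ell^2$. For $N(p)$ it is the pair of generators, with $-\ell^2=1/p$. For $C(4)$ we have $H^2(C;\Z)=\Z^4/(1,1,1,1)$. The class $v$ is the reduction of one of the four coordinate vectors, and this vector is the minimizer, with $-\ell^2=3/4$.

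The index of a reducible is odd, because $D_A$ is the sum of a complex operator and a real operator of index $-1$. So $\epsilon=\frac12$ for $N(4)$, and therefore $\epsilon=-\frac12$ for $C(4)$. In all cases the minimizer has index $-1$, and the other reducibles have positive index.

The interior of $C$ carries an ALE metric with $W^+=0$ and zero scalar curvature \cite{Kr, LeB}. By the Weitzenb\"ock formula, an $L^2$ self--dual form in the cokernel of $d_A^+$ is parallel, hence zero. This metric is conformal to an asymptotically cylindrical one. Regularity of the minimizer is conformally invariant and is an open condition. It therefore survives when we make the metric cylindrical far out on the end, and then perturb it so that all irreducible instantons are regular. The latter then have nonnegative index.
\end{proof}

Suppose that a closed simply connected $Y$ is cut along lens spaces $L_j$ into pieces of the above kinds, and let $w\in H^2(Y;\Z_2)$ be nonzero on each $L_j$. Insert necks of length $2T$. We use three standard results from the references above; for the estimates see also \cite[Section~7.2]{DK}.

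\smallskip
\noindent\textbf{(G1) Compactness.} As $T\to\infty$, a sequence of instantons with $w_2=w$ and index $d$ has a subsequence converging weakly to instantons $A_i$ on the pieces, with
\[
\sum_i\ind A_i+\sum_j\dim\Gamma_j\leq d .
\]
Equality holds exactly when no energy is lost at points or on the necks. The statement also holds when $w$ vanishes on a neck $\mathbb{RP}^3$. The flat connection on that neck is then trivial, and $\Gamma_j=SO(3)$.

\smallskip
\noindent\textbf{(G2) Gluing.} Suppose that every collection $(A_i)$ allowed by (G1) gives equality and consists of isolated regular instantons, and that $\prod{\rm Stab}(A_i)$ acts freely on the space $\prod\Gamma_j$ of gluing parameters. Then for large $T$ the moduli space of index $d$ is regular. It is the disjoint union, over all collections, of those components of $\prod\Gamma_j/\prod{\rm Stab}(A_i)$ for which the glued bundle has $w_2=w$. The instanton with parameter $\theta$ has the form $B(\theta)+a(\theta)$. Here $B(\theta)$ is the \emph{spliced} connection, obtained by cutting off the $A_i$ at $t=T/2$ and gluing. The term $a(\theta)$ and its first $\theta$--derivatives are uniformly $O(e^{-cT})$ for some $c>0$.

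\smallskip
\noindent\textbf{(G3) Linear gluing.} On each neck use the decaying weight from one side and the growing weight from the other. After scaling by constants, these weights fit together on $Y$. Consider a compact family of connections on the pieces, exponentially asymptotic to $\rho$. Let $V$ be a finite dimensional space of compactly supported sections such that the operators $(a,v)\mapsto D_{A_i}a+v$ are all onto. Then for large $T$ the corresponding operators of the spliced connections are onto, with uniformly bounded right inverses in the weighted norms. Cutting off and projecting identifies the direct sum of the kernel bundles on the pieces with the kernel bundle on $Y$. The correction made by the projection tends uniformly to zero as $T\to\infty$.

\smallskip
We take $c$ smaller than the rate of decay of instantons on the ends, and we take $\delta<c/10$.

\section{The construction}

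The first step is to find a fibration with a long singular fiber. For $r=1$ the following statement is contained in \cite[Proposition~3.1]{SS}, and we use the same argument.

\begin{prop}\label{p:mcg}
For every $r\geq 1$ the surface $E(2r)$ admits an elliptic Lefschetz fibration with a section and a singular fiber of type $I_{16r}$.
\end{prop}
\begin{proof}
Let $a=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ be the standard Dehn twists of the torus. The matrix $a^2b$ has trace zero, so $(a^2b)^{8r}=1$. This word has $24r$ letters, so by Moishezon's classification \cite{Mo} it defines a fibration on $E(2r)$. Moving each $a$ to the left turns the word into $a^{16r}$ followed by $8r$ conjugates of $b$. The relation also holds for the torus with a marked point, which gives the section.
\end{proof}

Let $F$ be a regular fiber and $s$ the section. Let $S_0,S_1,\dots$ be the $(-2)$--spheres of the $I_{16r}$ fiber in cyclic order, with $s$ meeting $S_0$.

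Fix $r_0,r_1,r_2\geq1$ and $p_1,p_2\in\{2,4\}$, and put $E_i=E(2r_i)$. For $j=1,2$ we find $C(p_j)$ in $E_j$ as a neighborhood of $S_3$ if $p_j=2$, and of $S_1\cup S_2\cup S_3$ if $p_j=4$. Let $Z_j$ be its complement.

In $E_0$ we find disjoint copies of $N(p_1)$ and $N(p_2)$. The core of the first is $S_3$ if $p_1=2$. If $p_1=4$, it is the sphere obtained by tubing $S_1$ to $S_3$ along an arc in $S_2$. The second is defined in the same way from $S_6,S_7,S_8$. Let $Z_0$ be the complement of the two disk bundles. Using any orientation reversing identifications of the boundaries, define
\[
X=Z_1\cup_{L_1}Z_0\cup_{L_2}Z_2 ,\qquad n=2(r_0+r_1+r_2)-1 .
\]

\begin{lem}\label{l:pieces}
Each $Z_i$ is simply connected. The lattice $H_2(Z_i;\Z)$ is even and contains $F$ and $s$. It also contains classes $e,f$ which are orthogonal to $F,s,S_1,\dots,S_9$ and satisfy $e^2=f^2=0$ and $e\cdot f=1$.
\end{lem}
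\begin{proof}
The group $\pi_1(Z_i)$ is normally generated by the fundamental groups of the boundary components. These are generated by the meridians of $S_3$ and $S_8$, which bound the disks $S_4\cap Z_i$ and $S_9\cap Z_0$.

The group $H_2(Z_i;\Z)$ is the orthogonal complement of the removed spheres in the even lattice $H_2(E_i;\Z)$. The classes $F,s,S_1,\dots,S_9$ span the sum of a hyperbolic plane and the negative definite lattice $A_9$. Their orthogonal complement is even and indefinite, has rank at least 11, and has cyclic discriminant group. An even indefinite lattice splits off a hyperbolic plane as soon as its rank exceeds the number of generators of its discriminant group by at least three \cite[Corollary~1.13.5]{Ni}.
\end{proof}

\begin{prop}\label{p:hom}
The manifold $X$ is homeomorphic to $E(n)\#(8-p_1-p_2)\cpkk$. Its Seiberg--Witten invariants vanish for both orientations.
\end{prop}
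\begin{proof}
By Lemma~\ref{l:pieces}, $X$ is simply connected. Adding the Betti numbers of the pieces gives
\[
b_2^+(X)=2n-1,\qquad b_2^-(X)=10n+7-p_1-p_2 .
\]
The boundaries of the disks $S_4\cap Z_1$ and $S_4\cap Z_0$ both generate $H_1(L_1;\Z)$, so they are homologous up to sign. The two disks therefore give a class in $H_2(X;\Z)$ of square
\[
\Big(-2+\frac{p_1-1}{p_1}\Big)+\Big(-2+\frac1{p_1}\Big)=-3 .
\]
So the intersection form is odd, as is that of $E(n)$, and Freedman's theorem \cite{Fr} gives the homeomorphism.

The Seiberg--Witten invariants vanish on any manifold which is cut by a lens space into two parts with $b_2^+>0$; see \cite{KMbook}. This applies to $L_1\subset X$ with either orientation of $X$.
\end{proof}

To compute $\Theta_X$ we have to keep track of Stiefel--Whitney classes under gluing. Consider the mod 2 classes
\[
u_0=s+S_4+S_9\ \text{ on } E_0,\qquad u_j=s+S_4\ \text{ on }E_j\quad(j=1,2).
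\]
They are nonzero on the lens spaces. On each removed plumbing fix the reducible instanton which Lemma~\ref{l:plumb} associates with the restriction of $u_i$, together with an identification of its limit with $\rho$.

A \emph{marking} of an instanton on $\hat Z_i$ is an identification of each of its limits with $\rho$, up to the identity component of $\Gamma$. Gluing a marked instanton to the fixed reducibles gives a bundle over $E_i$. We call its $w_2$ the \emph{type} of the marked instanton. The type lies in the affine space
\[
\T_i=u_i+H_2(Z_i;\Z_2)\subset H^2(E_i;\Z_2).
\]
Here $H_2(Z_i;\Z_2)=H^2(Z_i,\partial Z_i;\Z_2)$ injects into $H^2(E_i;\Z_2)$, because the plumbings are simply connected. Thus the type records the Stiefel--Whitney class of the bundle relative to the boundary. In particular, the types of three marked bundles determine $w_2$ of the glued bundle over $X$. We get an affine map
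\[
\gamma\colon\T_0\times\T_1\times\T_2\to H^2(X;\Z_2),
\]
whose linear part is induced by the inclusions $Z_i\subset X$.

Let $z_j$ generate $H_2(L_j;\Z_2)$. By the Mayer--Vietoris sequence, the image of $\gamma$ is the set of classes which are nonzero on both $L_1$ and $L_2$. Each fiber has four elements, related by the two moves
\begin{equation}\label{e:move}
(w_0,w_j)\mapsto(w_0+z_j,\,w_j+z_j),\qquad j=1,2 .
\end{equation}

If $p_j=4$, the marking at $L_j$ is unique. In this case $z_j=S_1+S_3$ in $H_2(E_j;\Z_2)$ and $w_j\cdot z_j=1$, so
\begin{equation}\label{e:four}
(w_j+z_j)^2\equiv w_j^2+2\pmod 4 .
\end{equation}
If $p_j=2$, there are two markings at $L_j$, and they differ by a reflection in $O(2)$. A lift of this element to $SU(2)$ anticommutes with a lift of the holonomy of $\rho$. So as a gauge transformation over $L_j$ it does not lift to $SU(2)$, and changing the marking adds $z_j$ to the type.

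Let $\nu_i(w_i)$ be the number of marked instantons on $\hat Z_i$ of index zero and type $w_i$.

\begin{lem}\label{l:count}
If $w_i^2\not\equiv2r_i\pmod4$, then $\nu_i(w_i)=0$. If $w_i^2\equiv2r_i \pmod 4$, then $\nu_i(w_i)$ is odd if and only if $r_i=1$ or $w_i\cdot F=1$.
\end{lem}
\begin{proof}
Gluing an instanton of index zero to the fixed reducibles gives a bundle of index zero over $E_i$, which has $p_1=-6r_i$. This proves the first claim.

For the second, stretch $E_i$ along $\partial Z_i$ and apply (G1) with $d=0$. The limit on $\hat Z_i$ has index at least 0, the limit on each plumbing has index at least $-1$, and each neck contributes 1. So equality holds, and the limits on the plumbings are the fixed reducibles. Their stabilizers are the identity components of the groups $\Gamma$. Hence (G2) identifies the moduli space on $E_i$ with the set of marked instantons of index zero and type $w_i$. Now use Lemma~\ref{l:don}.
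\end{proof}

\begin{lem}\label{l:section}
Let $A$ be an instanton of index zero on $\hat Z_j$, where $j\in\{1,2\}$, with limit $\rho$. Then the section $\xi$ extends from the end to a unit section of the bundle over all of $\hat Z_j$.
\end{lem}
\begin{proof}
Glue in the fixed reducible to get a bundle $\g$ over $E_j$. The reduction extends $\xi$ over the plumbing. Since $H^3(Z_j,\partial Z_j;\Z)=0$, it extends further over the complement of a ball in $Z_j$. Let $\ell\in H^2(E_j;\Z)$ be the Euler class of $\xi^\perp$. Then $\ell$ lifts $w_2(\g)$. The remaining obstruction, in $\pi_3(S^2)=\Z$, is $\pm(p_1(\g)-\ell^2)/4$. By changing the extension on the 2--cells we can replace $\ell$ with $\ell+2x$, for any $x\in H_2(Z_j;\Z)$. So it suffices to show that $\varphi(x)=x^2+\ell\cdot x$ takes every integer value on $H_2(Z_j;\Z)$.

We have
\[
\varphi(\alpha e+\beta f)=\alpha(2\beta+\ell\cdot e)+\beta\,\ell\cdot f .
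\]
If $\ell\cdot e$ is odd, choose $\beta$ with $2\beta+\ell\cdot e=1$ and vary $\alpha$. The case where $\ell\cdot f$ is odd is symmetric. If both are even, the choice $2\beta+\ell\cdot e=2$ gives all even values. Since $w_2(\g)$ is nonzero on $Z_j$, there is then a class $x$ orthogonal to $e$ and $f$ with $\ell\cdot x$ odd. As $\varphi(x)$ is odd, adding $x$ gives all odd values.
\end{proof}

\begin{thm}\label{t:theta}
Let $w=\gamma(w_0,w_1,w_2)$, and assume that $w_j^2\equiv2r_j\pmod 4$ for each $j\in\{1,2\}$ with $p_j=4$. Then
\[
\Theta_X(w)\equiv\nu_0(w_0)\,\nu_1(w_1)\,\nu_2(w_2)\pmod2 .
\]
\end{thm}
\begin{proof}
We have $b_2^+(X)=2n-1\equiv1\pmod4$. The class $w$ is nonzero on $L_1$, while $w_2(X)$ vanishes there, so $w\neq0,w_2(X)$. Three instantons of index zero glue to a bundle of index 2. If there is no such bundle with $w_2=w$, both sides are therefore zero, so assume that it exists.

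\emph{Step 1: the moduli space.} Stretch both necks and apply (G1) with $d\leq2$. The three limits have nonnegative index and the necks contribute 2. So $d=2$, and all three limits have index zero. By (G2) the metric is good for large $T$, and $M$ is a union of tori $SO(2)\times SO(2)$.

These tori correspond to triples of marked instantons of index zero with types in $\gamma^{-1}(w)$, taken up to simultaneous change of marking on both sides of a neck with $p_j=2$. For $p_j=2$ this change realizes the move \eqref{e:move}. For $p_j=4$ the move leads to a type which has no instantons of index zero, by \eqref{e:four} and Lemma~\ref{l:count}. So the number of tori is $\nu_0(w_0)\nu_1(w_1)\nu_2(w_2)$.

It remains to show that each torus has the spin structure of its invariant framing. Fix one, coming from $(A_0,A_1,A_2)$. For $j=1,2$ extend $\xi$ over $\hat Z_j$ by Lemma~\ref{l:section}, and let $g_\theta$ be the gauge transformation of $\hat Z_j$ which rotates by the angle $\theta$ about $\xi$. On the end, $g_\theta$ runs once around the identity component of $\Gamma_j$. Hence the spliced connections $B(\theta_1,\theta_2)$ can be realized on a fixed bundle, by splicing $g_{\theta_1}A_1$, $A_0$ and $g_{\theta_2}A_2$ with fixed gluing maps.

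\emph{Step 2: a framing of the index bundle.} Use decaying sections on $\hat Z_1$ and $\hat Z_2$, and growing sections on $\hat Z_0$. Normalize the weight on $X$ to be 1 on $Z_0$. The operators $D_{A_1}$ and $D_{A_2}$ are invertible, and $D_{A_0}$ is onto with a two--dimensional kernel $H$. By (G3) the operators $D_{B(\theta)}$ are onto, and we get a trivialization
\[
\tau\colon\ker D_{B(\theta)}\cong H
\]
of $I$ over the torus of spliced connections. We claim that $\tau$ induces the spin structure of Lemma~\ref{l:spin}. It suffices to check this on the two coordinate circles. We treat the circle $\theta_2=0$; the other is identical.

Write the bundle over $\hat Z_1$ as $\R\xi\oplus\xi^\perp$. Let $A'$ be the connection obtained from $A_1$ by dropping its off--diagonal part. It is fixed by every $g_\theta$. So
\[
A(\lambda e^{i\theta})=g_\theta\big(A'+\lambda(A_1-A')\big),\qquad 0\leq\lambda\leq1,
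\]
is an $SO(2)$--equivariant family of connections parametrized by the unit disk. Splicing it with $A_0$ and $A_2$ gives a disk bounded by our circle. This disk lies in $\B^*$, because $A_0$ is irreducible. The spin structure on the circle is the one which extends over the disk.

Choose a finite dimensional space $V$ of compactly supported sections over $\hat Z_1$ which makes all the operators $D_{A(\zeta)}$ onto, as in (G3). The rotations act on sections with weights 0 and 1 only, so we may enlarge $V$ to be invariant. The kernels of the stabilized operators form an equivariant bundle $K$ over the disk. Radial parallel transport for an invariant connection identifies it equivariantly with the product bundle with fiber $K_0$, the fiber at the center.

On the boundary circle $D_{A(\zeta)}$ is invertible, so the projection $\pi\colon K\to V$ is an isomorphism there. In our trivialization it is the loop
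\[
\pi_\theta=g_\theta\circ\pi_0\circ g_\theta^{-1}\colon K_0\to V .
\]
By (G3) the stabilized kernel bundle on $X$ is $K\oplus H$, and its projection to $V$ is arbitrarily close to $(\pi,0)$. Therefore the obstruction to extending $\tau$ stably over the disk is the class of the loop $\pi_\theta$ in $\pi_1(SO)=\Z_2$.

This class is the difference, mod 2, of the complex dimensions of the weight one parts of $K_0$ and $V$. That difference is the complex index $k$ of $D_{A'}$ on $\xi^\perp$. On the summand $\R\xi$, the operator $D_{A'}$ is the untwisted operator $d^*\oplus d^+$ on decaying forms, which has index $-1-b_2^+(Z_1)=-4r_1$. Hence
\[
0=\ind A_1=\ind A'=2k-4r_1 .
\]
So $k=2r_1$ is even, and the claim follows.

\emph{Step 3: comparison with the invariant framing.} For a 1--form $y$ with values in the bundle, define its flux through a slice of a neck or an end as
\[
\int_{\{t\}\times L_j}\langle y(\partial_t),\xi\rangle ,
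\]
where $t$ is the distance from $Z_0$. The limiting fluxes on the two ends define a linear map $\Phi\colon H\to\R^2$. An element of $\ker\Phi$ decays, and so it is zero. Thus $\Phi$ is an isomorphism.

Let $y\in\ker D_B$, where $B=B(\theta)$. Up to sign, $\partial B/\partial\theta_j$ equals $d_B\xi$ on the side of the $j$th neck containing $Z_j$, and it is zero elsewhere. Since $d_B^*y=0$, Stokes' theorem shows that
\begin{equation}\label{e:pair}
\langle y,\partial B/\partial\theta_j\rangle_{L^2}
\end{equation}
is, up to a fixed sign, the flux of $y$ through the middle of that neck.

The equation $d_B^*y=0$ also shows that, for $0\leq t\leq T$, the $t$--derivative of the flux is bounded by a constant times $e^{-ct}\|y\|_{L^2(\{t\}\times L_j)}$. So if $y$ has weighted norm one, its flux through the middle differs from its flux at $t=R$ by $O(e^{-(c-\delta)R})$, uniformly in $T$. For fixed $R$, (G3) shows that the flux of $y$ at $t=R$ approaches that of $\tau(y)$ as $T\to\infty$. Consequently the two functionals \eqref{e:pair} converge, up to the fixed signs and uniformly in $\theta$, to $\Phi\circ\tau$. For large $T$ they give a trivialization of $\ker D_B$ which is homotopic to $\tau$, after a constant change of basis.

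Now move from $B(\theta)$ to the instanton $A(\theta)=B(\theta)+a(\theta)$ along the straight segment. The weight on $X$ varies by a factor of $e^{2\delta T}$, while $a$ and $\partial a/\partial\theta_j$ are $O(e^{-cT})$. Since $\delta<c/10$, the operators remain onto along the segment, and the functionals \eqref{e:pair} continue to trivialize their kernels.

At the endpoint we have $\ker D_A=T_{[A]}M$. The $L^2$ projection of $\partial A/\partial\theta_j$ to this space is the coordinate vector $\partial/\partial\theta_j$. So our trivialization is the metric dual of the invariant framing, and is homotopic to it. By Step 2 the torus is the nonzero element of $\Omega_2^{\rm spin}$, and Step 1 finishes the proof.
\end{proof}

\begin{cor}\label{c:irr}
The manifold $X$ is irreducible.
\end{cor}
\begin{proof}
All classes in this proof have $\Z_2$ coefficients. Choose $w_i\in\{u_i,\,u_i+e+f\}$ with $w_i^2\equiv2r_i\pmod4$, and put $w=\gamma(w_0,w_1,w_2)$. Write $F_i$ for the fiber in $Z_i$, so that $w_i\cdot F_i=1$. Set
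\[
U_i=\{x\in H_2(Z_i;\Z_2)\mid x\cdot F_i=0\},\qquad
R_i=\{x\in U_i\mid (w_i+x)^2=w_i^2\in\Z_4\}.
\]
By Theorem~\ref{t:theta} and Lemma~\ref{l:count},
\begin{equation}\label{e:good}
\Theta_X(w+x_0+x_1+x_2)=1\quad\text{for all }x_i\in R_i .
\end{equation}

The set $R_i$ spans $U_i$. Indeed, for $x\in U_i$ exactly one of $x$ and $x+F_i$ lies in $R_i$. Choose $e'\in\{e,e+F_i\}$ and $f'\in\{f,f+F_i\}$ in $R_i$. As $e'\cdot f'=1$, we have $e'+f'\notin R_i$. So $e'+f'+F_i\in R_i$, and $F_i$ lies in the span. Notice also that $e'$ and $f'$ have distinct nonzero images in $H_2(X;\Z_2)$.

Suppose that $X=Y_1\#Y_2$, and let $H^2(X;\Z_2)=V_1\oplus V_2$ be the corresponding orthogonal splitting. By Proposition~\ref{p:sum}, every class in \eqref{e:good} lies in $V_1\cup V_2$. Say $w\in V_1$. Let $x\in R_i$ be nonzero in $X$. Choose $x'\in R_k$, with $k\neq i$, whose image in $X$ differs from $0$ and from $x$. The classes
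\[
w,\quad w+x,\quad w+x',\quad w+x+x'
\]
are distinct, nonzero, lie in $V_1\cup V_2$, and have sum zero. Those lying in $V_1$ have sum zero, and so do those lying in $V_2$. Neither group can have one or two members, so all four classes lie in $V_1$. Hence $x\in V_1$, and $V_1$ contains the image of every $U_i$.

A class $v\in V_2$ is therefore orthogonal to each $U_i$. After adding a combination of the $F_i$, it restricts to zero on each $Z_i$, and then it is a combination of $z_1$ and $z_2$. Thus $V_2$ is contained in the span of $F_0,F_1,F_2,z_1,z_2$. These classes are represented by disjoint surfaces, each of which can be pushed off itself, so the intersection form vanishes on their span. Since the form is nondegenerate on $V_2$, we get $V_2=0$. So the simply connected manifold $Y_2$ is a homotopy sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:m1}]
Take $p_1=p_2=4$, $r_1=r_2=1$ and $r_0=(n-3)/2$. By Proposition~\ref{p:hom}, $X$ is homeomorphic to $E(n)$ and has no Seiberg--Witten basic classes with either orientation. It is irreducible by Corollary~\ref{c:irr}.
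\end{proof}

\subsection{4--manifolds with $b_2^+$ odd and $c_1^2<0$}

Replacing a neck of order four by a neck of order two lowers $c_1^2$ by two. If both necks have order two, we can compute $\Theta_X$ on almost all classes, and this is enough to distinguish some of the manifolds from one another.

\begin{lem}\label{l:zero}
Let $p_1=p_2=2$. If $w$ is nonzero on every $Z_i$ and vanishes on $L_1$ or on $L_2$, then $\Theta_X(w)=0$.
\end{lem}
\begin{proof}
In (G1) the three limits are irreducible and have nonnegative index, while the necks contribute at least $3+1$. So for long necks there is no instanton of index at most 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:m2}]
For the first statement take $(p_1,p_2)=(2,4)$ and $(2,2)$, and apply Proposition~\ref{p:hom} and Corollary~\ref{c:irr}.

For the second, let $p_1=p_2=2$ and $m=(n+1)/2\geq6$. Consider the three manifolds with
\[
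(r_0,r_1,r_2)=(m-2,1,1),\quad(m-3,1,2),\quad(m-4,2,2).
\]
Their signature is nonzero, so any diffeomorphism between them preserves the orientation. It therefore preserves the proportion of classes in $H^2(X;\Z_2)$ on which $\Theta_X=1$. We estimate this proportion.

Let $\phi_i$ be the proportion of elements of $\T_i$ on which $\nu_i$ is odd. Adding $s$ changes $w_i\cdot F$. When $w_i\cdot F=1$, adding $F$ changes $w_i^2$ by 2. So Lemma~\ref{l:count} gives $\phi_i=\frac14$ if $r_i\geq2$. If $r_j=1$, the classes with $w_j\cdot F=0$ contribute as well. On every coset of the span of $e$ and $f$, the square takes both values 0 and 2 mod 4. Hence in this case $\phi_j$ is a fixed number $\phi\geq\frac14+\frac12\cdot\frac14=\frac38$.

The image of $\gamma$ is a quarter of $H^2(X;\Z_2)$. By Theorem~\ref{t:theta} it contributes $\frac14\phi_0\phi_1\phi_2$ to the proportion. For our three manifolds this number is
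\[
\frac{\phi^2}{16},\qquad\frac{\phi}{64},\qquad\frac1{256},
\]
and any two of these differ by at least $2^{-9}$.

By Lemma~\ref{l:zero}, every other class with $\Theta_X=1$ vanishes on some $Z_i$. The image of the restriction map to $H^2(Z_i;\Z_2)$ contains all classes vanishing on $\partial Z_i$, so it has dimension at least $b_2(Z_i)-2\geq19$. These remaining classes therefore contribute at most $3\cdot2^{-19}<2^{-9}$. The three proportions are thus different, and the three manifolds are pairwise nondiffeomorphic.
\end{proof}

\end{document}
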